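\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\Lap}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\tu}{\tilde{u}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title{Spreading of eigenfunctions in rational polygons}
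\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $u$ be a normalized Dirichlet or Neumann eigenfunction of frequency
$\lambda$ on a polygon whose angles are rational multiples of $\pi$. We show
that diffraction at the vertices forces $u$ to spread to every open set
$\omega$, even one that the trajectories carrying $u$ never reach. On every
such polygon, and on every translation surface,
$\norm{u}_{L^2(\omega)}\geq c\exp(-\lambda^{2/3+\ep})$. Thus exponential
localization never occurs. On every right-angled polygon and every
translation surface, after almost any horizontal stretch,
$\norm{u}_{L^2(\omega)}\geq c\lambda^{-10}$. The stretches for which no
polynomial bound holds form a set of Hausdorff dimension zero. The estimates
apply to quasimodes as well. In particular, in almost every right-angled
polygon, damping on an arbitrary open set makes waves decay polynomially.
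\end{abstract}

\maketitle

\section{Introduction}
How small can a normalized eigenfunction of frequency $\lambda$ be on a fixed
open set $\omega$? Carleman estimates give the lower bound $e^{-C\lambda}$
\cite{DF,LR}, and the sphere and the disk show that in general nothing better
is true. If $u$ is concentrated on trajectories that miss $\omega$,
propagation of singularities gives no lower bound at all. An improvement
requires some way for waves to spread across trajectories.

Wunsch \cite{W1} found one in completely integrable systems: on a
nondegenerate rational torus, Lagrangian regularity spreads transversally to
the flow. In two dimensions it follows, under a convexity hypothesis, that
the wavefront set of a quasimode concentrated on such a torus is the whole
torus \cite{W2}. See \cite{AFM} for the corresponding theory of semiclassical
measures. On flat tori there is a lower bound independent of $\lambda$ on
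every open set \cite{Ja,AM}, and the same is true, for quite different
reasons, on Anosov surfaces \cite{DJN}.

We study the question for billiards in rational polygons. Here the invariant
tori are replaced by surfaces of higher genus, and variables no longer
separate. Marklof and Rudnick \cite{MR} proved that almost all eigenfunctions
equidistribute in position. For \emph{all} eigenfunctions, Hassell, Hillairet
and Marzuola \cite{HHM} proved a uniform lower bound when $\omega$ is a
neighborhood of all the vertices. Their work builds on that of Burq and
Zworski \cite{BZ}, and was extended to polyhedra in \cite{CGM}. For a general
$\omega$ a uniform bound is not expected, because of the ``superscars'' of
Bogomolny and Schmit \cite{BS} on bands of periodic orbits. (For stretched
stadiums, Li and Zworski \cite{LZ} have recently proved that such modes
exist.) To our knowledge, nothing better than the exponential bound was known
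for a general open set in any non-integrable polygon.

We show that in every rational polygon, and for every nonempty open $\omega$,
$$
\norm{u}_{L^2(\omega)}\geq c\exp(-\lambda^{2/3+\ep}).
$$
We also show that $u$ can be smaller than every power of $\lambda$ only if
its eigenvalue lies in an extremely tight cluster of unbounded size. These
statements make up Theorem~A. For right-angled polygons, and for translation
surfaces, we may stretch the horizontal variable. For almost every stretch we
obtain
$$
\norm{u}_{L^2(\omega)}\geq c\lambda^{-10},
$$
with an exponent depending neither on the table nor on $\omega$. This is
Theorem~B. Both theorems are estimates for arbitrary functions in the domain
of the Laplacian, so they apply to quasimodes and to damped waves.

\begin{example}
Let $\Omega$ be the L-shaped union of $(0,2a)\times(0,1)$ and
$(0,a)\times(0,2)$. For $\chi\in C_c^\infty(a,2a)$, the functions
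$u=\chi(x)\sin(n\pi y)$ satisfy $(\Lap-n^2\pi^2)u=O(1)$. They vanish outside
one arm of $\Omega$, as do the vertical trajectories that carry them.
Theorem~B limits how far such quasimodes can be improved. For almost every
$a$, a normalized quasimode with error $o(\lambda^{-10})$ has norm at least
$c\lambda^{-10}$ on any given disk, in either arm.
\end{example}

The proofs have two parts. Almost every ray leaving a vertex reaches
$\omega$. If $u$ is small on $\omega$, the wave diffracted by the vertex is
therefore small in almost every direction. We combine the classical
scattering formula for a cone \cite{CT} with subharmonicity to conclude that
$u$ is, to high accuracy, not diffracted at all. The second part uses the
fact that diffraction is the only obstruction to translating a solution (cf.\
\cite{Fo}). Small translates of $u$ are again quasimodes that are small on
$\omega$. If few quasimodes are available, some combination of these
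translates is nearly an eigenvector of translation, and such a function
cannot be small on an open set. This last step is a quantitative relative of
the argument by which Bardos, Lebeau and Rauch \cite{BLR} exclude invisible
solutions. The idea of varying a stretching parameter comes from Hassell
\cite{Ha}.

We do not know whether a polynomial bound holds in every rational polygon,
and we do not claim that the exponents $2/3$ and $10$ are sharp. Irrational
polygons are not treated.

\section{Rational polygons}
Let $M$ be a compact connected \emph{translation surface}; see \cite{MT} for
background. It is flat away from a finite set $\Sigma$ of cone points, whose
angles are multiples of $2\pi$. The vector fields $\pa_x,\pa_y$ are globally
defined on $M_0=M\setminus\Sigma$. By marking a point if necessary, we assume
$\Sigma\neq\emptyset$. A \emph{saddle connection} is a straight segment in
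$M_0$ with both ends in $\Sigma$. We use two facts about geodesics on $M$.
\begin{enumerate}
\item[(G1)] All but countably many directions contain no saddle connection.
In a direction with none, every ray issuing from a cone point is infinite and
dense. Moreover, given a nonempty open set, every sufficiently long segment
in $M_0$ in that direction meets it \cite{MT}.
\item[(G2)] The lengths of the closed geodesics in $M_0$ are bounded below.
Those of length at most $\ell$ have $O(\ell^2)$ different directions
\cite{Ma}.
\end{enumerate}

Let $\Lap\geq0$ be the self-adjoint operator of the form
$\norm{\pa_xu}^2+\norm{\pa_yu}^2$ on $H^1(M)$, and let $\dom$ be its domain.
Unmarked norms are $L^2$ norms, and $\norm{u}_\omega$ means
$\norm{u}_{L^2(\omega)}$. Points have zero capacity, so $C_c^\infty(M_0)$ is
dense in $H^1(M)$, and $\pa_x,\pa_y$ are skew-symmetric on $H^1(M)$. The
eigenvalues $0=E_1<E_2\leq\dots$ satisfy $E_n\asymp n$ for $n\geq2$, by
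Dirichlet--Neumann bracketing.

A connected polygon $\Omega\subset\RR^2$, possibly with holes, is
\emph{rational} if the linear parts of the reflections in its sides generate
a finite group $G$. Gluing copies of $\Omega$ indexed by $G$ along their
sides gives a translation surface, the \emph{unfolding} of $\Omega$. Even
reflection carries the domain of the Neumann Laplacian on $\Omega$ into
$\dom$, and odd reflection does the same for the Dirichlet Laplacian. Both
maps intertwine the operators. Hence an estimate of the following kind on the
unfolding implies the same estimate on $\Omega$, with either boundary
condition and with a different constant.

\begin{definition}
An open set $\omega$ \emph{controls with loss} $K(\lambda)$ if
\begin{equation}\label{control}
\norm{u}\leq K(\lambda)\big(\norm{u}_\omega+\norm{(\Lap-\lambda^2)u}\big)
\quad\text{for all }u\in\dom,\ \lambda\geq1.
\end{equation}
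\end{definition}

For $\lambda$ in a bounded set and $\omega\neq\emptyset$, \eqref{control}
holds with a constant. Otherwise compactness would give an eigenfunction
vanishing on $\omega$, whereas eigenfunctions are real-analytic on the
connected set $M_0$. So only large $\lambda$ will concern us.

\begin{theorema}
Let $\omega$ be a nonempty open subset of a translation surface $M$.
\begin{enumerate}
\item For every $\ep>0$, $\omega$ controls with loss
$C_\ep\exp(\lambda^{2/3+\ep})$. The same holds in every rational polygon,
with Dirichlet or Neumann conditions.
\item Fix $\alpha\geq1$, and let $m=m_\alpha(\lambda)$ be the number of
eigenvalues of $M$ in
$[\lambda^2-\lambda^{-\alpha},\lambda^2+\lambda^{-\alpha}]$. For all large
$\lambda$, \eqref{control} holds with
$K(\lambda)=\lambda^{(2\alpha+12)(m+1)}$.
\end{enumerate}
\end{theorema}

\section{Stretching}
For $a>0$, let $M_a$ be obtained by composing the charts of $M$ with
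$(x,y)\mapsto(ax,y)$. Up to scaling, this family is the Teichm\"uller
geodesic through $M$. A polygon $\Omega$ is \emph{right-angled} if its sides
are parallel to the axes. Its stretch $\Omega_a$ is then right-angled too,
and the unfolding of $\Omega_a$ is the stretch of the unfolding of $\Omega$.

\begin{theoremb}
Let $M$ be a translation surface and let $N>9$. There is a set
$Z_N\subset(0,\infty)$ of Hausdorff dimension at most $6/(N-3)$ such that,
for $a\notin Z_N$, every nonempty open set $\omega\subset M_a$ controls with
loss $C_{a,\omega}\lambda^N$.

The same holds for the stretches $\Omega_a$ of any right-angled polygon, with
Dirichlet or Neumann conditions.
\end{theoremb}

Thus $N=10$ works for almost every $a$, and some $N$ works for every $a$
outside a set of dimension zero.

\begin{example}
Let $a$ lie outside this last set, and let $u_h$ be normalized with
$(h^2\Lap-1)u_h=O(h^\infty)$. Then $u_h$ is not $O(h^\infty)$ on any open
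set. Its semiclassical wavefront set therefore lies over every interior point
of $\Omega_a$. This is a counterpart, for non-integrable polygons, of the
theorem of \cite{W2} recalled in the introduction.
\end{example}

For the damped wave equation, the general decay rate of the energy given by
Carleman estimates is $(\log t)^{-2}$ \cite{Le}. Our theorems improve it
without any assumption on where the damping lies.

\begin{corollary}
Let $\Omega$ be a rational polygon. Let $0\leq W\in L^\infty(\Omega)$ be
bounded below by a positive constant on some nonempty open set. Let $v$ solve
$\pa_t^2v+\Lap v+W\pa_tv=0$ with Dirichlet conditions and data
$(v_0,v_1)\in\dom\times H_0^1$. Then, for $t\geq2$ and every $\ep>0$,
$$
\norm{\nabla v(t)}^2+\norm{\pa_tv(t)}^2\leq
C_\ep(\log t)^{-3+\ep}\big(\norm{\Lap v_0}^2+\norm{\nabla v_1}^2\big).
$$
For almost every stretch of a right-angled polygon, and every such $W$, the
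factor $(\log t)^{-3+\ep}$ may be replaced by $t^{-1/11}$.
\end{corollary}
\begin{proof}
If $(\Lap-\lambda^2+i\lambda W)u=g$, then
$\lambda\norm{W^{1/2}u}^2\leq\norm{g}\norm{u}$. Hence \eqref{control} gives
$$
\norm{u}\leq CK\big(\norm{g}+(\lambda\norm{g}\norm{u})^{1/2}\big),
\quad\text{and so}\quad\norm{u}\leq C\lambda K^2\norm{g}.
$$
The generator of the damped wave semigroup has no imaginary spectrum, by
unique continuation, and its resolvent at $\pm i\lambda$ is then
$O(\lambda^2K^2)$; see \cite{AL} for this standard reduction. For a bounded
semigroup on a Hilbert space with no imaginary spectrum, a resolvent bound
$O(\exp(C\lambda^s))$ gives decay $O((\log t)^{-1/s})$ for data in the domain
of the generator \cite{BD}. A bound $O(\lambda^s)$ gives decay $O(t^{-1/s})$
\cite{BT}. Take $s$ slightly above $2/3$ in the first case and $s=22$ in the
second, and square.
\end{proof}

\section{Diffraction}
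From now on $\lambda$ is large, and the constants $c,C>0$ do not depend on
$\lambda$ or $u$. Fix $r_*<1/4$ such that the disks $B(p,3r_*)$,
$p\in\Sigma$, are disjoint and isometric to disks in cones. Near a point $p$
of angle $2\pi k$ we use polar coordinates $(r,\phi)$, with
$\phi\in\RR/2\pi k\ZZ$.

We need the following properties of Bessel functions of order $\nu\geq0$:
\begin{gather}
\abs{J_\nu(s)}\leq\min\big(1,(s/2)^\nu/\Gamma(\nu+1)\big)\qquad(s\geq0),
\label{B1}\\
\int_0^tJ_\nu(s)^2s\,ds\geq ct\qquad(t\text{ large},\ \nu\leq t/2),
\label{B2}\\
0<J_\nu(s)\leq2^{-\nu/2}J_\nu(2s)\qquad(0<s\leq\nu/4).\label{B3}
\end{gather}
For \eqref{B1}, and the asymptotics and integral formulas used below, see
\cite[Chapter~10]{NIST}. For \eqref{B2}, note that $y=s^{1/2}J_\nu(s)$ solves
$y''+(1-(\nu^2-\frac14)s^{-2})y=0$. Hence $y^2+y'^2\asymp1$ on $s\geq3t/4$,
as it is at infinity. For \eqref{B3}, $y=sJ_\nu'/J_\nu$ satisfies
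$sy'=\nu^2-s^2-y^2$ and $y(0)=\nu$, whence $y\geq(\nu^2-s^2)^{1/2}$ on
$(0,\nu)$.

Let $u\in\dom$ and $f=(\Lap-\lambda^2)u$. The Dirichlet eigenvalues of
$B(p,r)$ are proportional to $r^{-2}$. As $r$ runs over $[r_*,2r_*]$, only
$O(\lambda^2)$ of them come near $\lambda^2$, and each is within $c$ of
$\lambda^2$ on a set of length $O(c\lambda^{-2})$. For small $c$ we may
therefore choose $r_1=r_1(\lambda)\in[r_*,2r_*]$ such that none is within $c$
of $\lambda^2$. Let $u_1$ solve $(\Lap-\lambda^2)u_1=f$ on $B(p,r_1)$ with
Dirichlet conditions. Then
\begin{equation}\label{expansion}
u=u_0+u_1,\qquad\norm{u_1}\leq C\norm{f},\qquad
u_0=\sum_{\nu\in\ZZ/k}c_\nu J_{\abs{\nu}}(\lambda r)e^{i\nu\phi}
\quad\text{on }B(p,r_1).
\end{equation}
The $c_\nu$ depend linearly on $u$. By \eqref{B2},
\begin{equation}\label{crude}
\abs{c_\nu}\leq C\lambda^{1/2}\norm{u_0}\qquad(\abs{\nu}\leq\lambda r_*/2).
\end{equation}
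By \eqref{B3} and orthogonality, if $2\rho\leq r_*$ and $u_0'$ is any part of
the series in which $\abs{\nu}\geq4\lambda\rho$, then
\begin{equation}\label{tail}
\norm{u_0'}_{B(p,\rho)}\leq2^{-2\lambda\rho}\norm{u_0}.
\end{equation}

The terms with $\nu\in\ZZ$ do not see the cone point. We call a function
\emph{planar} on $B(p,R)$ if it is the pullback, under
$(r,\phi)\mapsto re^{i\phi}$, of a solution of $(\Lap-\lambda^2)v=0$ on a
Euclidean disk. The next result is the key to both theorems.

\begin{proposition}\label{prop:planar}
Let $\omega\subset M$ be nonempty and open, and let $0<\delta<1$. There are
$c,C>0$ with the following property. Let $\lambda\geq C$ and
$\lambda^{-1}\leq R\leq c$. Let $u\in\dom$ satisfy $\norm{u}=1$ and
$\norm{f}\leq1$, where $f=(\Lap-\lambda^2)u$, and set
$$
\beta=\norm{u}_\omega+\norm{f}+e^{-c\lambda}.
$$
Then there is $\tu\in\dom$, planar on $B(p,R)$ for every $p\in\Sigma$, such
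that
$$
\norm{u-\tu}+\lambda^{-2}\norm{(\Lap-\lambda^2)\tu}
\leq Ce^{C\lambda R}\beta^{1-\delta}.
$$
\end{proposition}
\begin{proof}
We work at one cone point $p$, and show that the $c_\nu$ with $\nu\notin\ZZ$
are small.

\emph{Step 1: a beam.} We use the Gaussian beam with a complex source point
\cite{De}. On the half-plane $x_1>0$ set
$$
b=(\pi\lambda/2)^{1/2}e^{-\lambda}H_0^{(1)}(\lambda\varrho),\qquad
\varrho=\big((x_1-i)^2+x_2^2\big)^{1/2}=\varrho_1-i\varrho_2,\quad
\varrho_1,\varrho_2>0.
$$
This is an exact solution of $(\Lap-\lambda^2)b=0$. One computes that
$x_1=\varrho_1\varrho_2$ and $x_2^2=(1+\varrho_1^2)(1-\varrho_2^2)$. Hence
$x_1\leq\varrho_1\leq\abs{x}$ and $1-\varrho_2\geq x_2^2/(2+2\abs{x}^2)$. Let
$(r,\psi)$ be polar coordinates. The asymptotics of the Hankel function give,
for $r\geq r_*/16$ and $\abs{\psi}\leq1$,
\begin{equation}\label{beam}
\abs{b}+\lambda^{-1}\abs{\nabla b}+\lambda^{-1}\abs{\pa_\psi b}\leq
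Cr^{-1/2}\exp\Big(-\frac{\lambda x_2^2}{2+2r^2}\Big).
\end{equation}
For fixed $\lambda$, as $r\to\infty$,
\begin{equation}\label{farfield}
b\sim r^{-1/2}e^{i(\lambda r-\pi/4)}e^{\lambda(\cos\psi-1)},\qquad
\pa_rb\sim i\lambda b.
\end{equation}

Let $\kappa(r)$ be smooth, equal to $0$ for $r\leq r_*/16$ and to $1$ for
$r\geq r_*/8$. Let $\chi\in C_c^\infty(-1,1)$ be real and even, and equal to
$1$ on $[-\frac12,\frac12]$. Given an angle $\theta$ at $p$, put
$\psi=\phi-\theta$, so that the beam points along the ray $\phi=\theta$.
Define
$$
F_\theta^+(v)=\int v\,\chi(\psi)\,[\Lap,\kappa]b,\qquad
F_\theta^-(v)=\int v\,\chi(\psi)\,[\Lap,\kappa]\overline{b}.
$$
These are fluxes across an annulus, and
$\abs{F_\theta^\pm(v)}\leq C\lambda\norm{v}_{B(p,r_*/8)}$.

\emph{Step 2: the flux of a mode.} Let
$v_\nu=J_{\abs{\nu}}(\lambda r)e^{i\nu\phi}$, regarded as a solution on the
infinite cone. We have
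$$
(\Lap-\lambda^2)(\kappa\chi b)=\chi[\Lap,\kappa]b
-\kappa r^{-2}(\chi''b+2\chi'\pa_\psi b).
$$
By \eqref{beam}, the last term has $L^1$ norm $O(e^{-c\lambda})$, while
$\abs{v_\nu}\leq1$. Apply Green's formula to $v_\nu$ and $\kappa\chi b$ on
$r<t$, and let $t\to\infty$. Using \eqref{farfield} and
$J_{\abs{\nu}}(s)=(2/\pi s)^{1/2}\cos(s-\pi\abs{\nu}/2-\pi/4)+O(s^{-3/2})$,
we find
\begin{equation}\label{mode}
F_\theta^\pm(v_\nu)=\mp2iA(\nu)e^{\pm i\pi\abs{\nu}/2}e^{i\nu\theta}
+O(e^{-c\lambda}),
\end{equation}
uniformly in $\nu$ and $\theta$, where
$$
A(\nu)=(\lambda/2\pi)^{1/2}\int\chi(\psi)e^{\lambda(\cos\psi-1)}
\cos(\nu\psi)\,d\psi.
$$
Schl\"afli's integral gives
$A(\nu)=(2\pi\lambda)^{1/2}e^{-\lambda}I_{\abs{\nu}}(\lambda)
+O(e^{-c\lambda})$. In Poisson's integral
$$
I_\nu(\lambda)=\frac{(\lambda/2)^\nu}{\sqrt{\pi}\,\Gamma(\nu+\frac12)}
\int_{-1}^1(1-t^2)^{\nu-1/2}e^{\lambda t}\,dt,
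$$
keep only the interval $\nu+1\leq\lambda(1-t)\leq2(\nu+1)$. This yields
$I_\nu(\lambda)\geq c\lambda^{-1/2}e^\lambda(2e^2)^{-\nu}$ for
$0\leq\nu\leq\lambda/2-1$. Hence, for some $c_1\in(0,r_*/2)$,
\begin{equation}\label{Alower}
A(\nu)\geq c\,15^{-\abs{\nu}}\qquad(\abs{\nu}\leq c_1\lambda).
\end{equation}

Now set
$$
g_\pm(\theta)=\sum_{\abs{\nu}\leq\lambda r_*/2}
A(\nu)c_\nu e^{\pm i\pi\abs{\nu}/2}e^{i\nu\theta}.
$$
Combining \eqref{expansion}, \eqref{crude}, \eqref{mode}, and \eqref{tail}
with $\rho=r_*/8$, we get
\begin{equation}\label{gF}
F_\theta^\pm(u)=\mp2ig_\pm(\theta)+O(\lambda\norm{f}+e^{-c\lambda}).
\end{equation}
In particular $\abs{g_\pm}\leq C\lambda$ everywhere.

\emph{Step 3: rays that reach $\omega$.} Call $\theta$ \emph{lit} if the ray
from $p$ at angle $\theta$ stays in $M_0$ up to some time $T>1$ at which it
lies in $\omega$. The lit angles form an open set, whose complement is
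countable by (G1).

Let $\theta$ be lit. For small $d>0$, the region
$$
r\geq r_*/16,\qquad\abs{\psi}\leq1,\qquad\abs{x_2}\leq d,\qquad x_1\leq T+d
$$
is isometrically immersed in $M_0$ along the ray, and its part $x_1\geq T$ is
mapped into $\omega$. Multiply $\kappa\chi b$ by a cutoff in $x_2$ equal to
$1$ for $\abs{x_2}\leq d/2$, and by a cutoff in $x_1$ equal to $1$ for
$x_1\leq T$, so that the product is supported in this region. Push it forward
to $\Psi\in C_c^\infty(M_0)$. By \eqref{beam}, $(\Lap-\lambda^2)\Psi$ is the
sum of $\chi[\Lap,\kappa]b$, a term $O(\lambda)$ supported in $\omega$, and a
term $O(e^{-c\lambda})$. Since $\int u(\Lap-\lambda^2)\Psi=\int f\Psi$, we
get $\abs{F_\theta^+(u)}\leq C\lambda\beta$. The same argument applies to
$\overline{b}$. By \eqref{gF},
\begin{equation}\label{lit}
\abs{g_\pm(\theta)}\leq C\lambda\beta.
\end{equation}
The choices of $T$ and $d$ are locally uniform in $\theta$. So \eqref{lit}
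holds uniformly on any compact set of lit angles, provided that the constant
$c$ in the definition of $\beta$ is small enough.

\emph{Step 4: the diffracted wave.} Choose a compact set
$L\subset\RR/2\pi k\ZZ$, of relative measure at least $1-\delta/3$, such that
$\theta$ and $\theta\pm\pi$ are lit for all $\theta\in L$. Compare the wave
leaving $p$ at angle $\theta$ with the wave arriving from angle $\theta+\pi$.
The terms with $\nu\leq0$ cancel exactly:
$$
g_+(\theta+\pi)-g_-(\theta)=2i\sum_{0<\nu\leq\lambda r_*/2}
\sin(\pi\nu)e^{i\pi\nu/2}A(\nu)c_\nu e^{i\nu\theta}.
$$
The right side is a polynomial $Q$ in $z=e^{i\theta/k}$. It is
$O(\lambda\beta)$ on $L$, and $O(\lambda)$ on the whole unit circle. Now
$\log\abs{Q}$ is subharmonic, and the Poisson kernel at a point with
$\abs{z}=1/2$ is at most $3$. Hence $\abs{Q}\leq C\lambda\beta^{1-\delta}$ on
$\abs{z}=1/2$. Cauchy's inequalities and \eqref{Alower} give
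\begin{equation}\label{coefficients}
\abs{c_\nu}\leq C\lambda\,(15\cdot2^k)^{\abs{\nu}}\beta^{1-\delta}
\qquad(\nu\notin\ZZ,\ \abs{\nu}\leq c_1\lambda)
\end{equation}
for $\nu>0$. For $\nu<0$ we use $g_+(\theta-\pi)-g_-(\theta)$ in the same
way. This is a polynomial in $e^{-i\theta/k}$, with coefficients
$2i\sin(\pi\abs{\nu})e^{i\pi\abs{\nu}/2}A(\nu)c_\nu$.

\emph{Step 5: removing the diffracted wave.} Let $R\leq c_1/12$, and let $v$
be the sum of $u_1$ and the terms of $u_0$ with $\nu\notin\ZZ$. Use
\eqref{coefficients} and \eqref{B1} for $\abs{\nu}\leq c_1\lambda$, and
\eqref{tail} with $\rho=c_1/4$ for the remaining terms. This gives
$$
\norm{v}_{B(p,3R)}\leq Ce^{C\lambda R}\beta^{1-\delta}.
$$
Since $(\Lap-\lambda^2)v=f$ and $R^{-1}\leq\lambda$, Caccioppoli's inequality
bounds $\lambda^{-1}\norm{\nabla v}_{B(p,2R)}$ in the same way. Let $\chi_0$
be a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2)$. Subtract
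$\chi_0(r/R)v$ from $u$ at each cone point. The result $\tu$ has the required
properties.
\end{proof}

\section{Counting eigenvalues}
Part (1) of Theorem~A requires a bound on the size of a cluster of
eigenvalues. The method, following wave packets for a long time, is the usual
one for improving remainders in Weyl's law (see \cite{Iv}). The exponent is
Sierpi\'nski's exponent in the circle problem.

\begin{lemma}\label{lemma:count}
For every $\ep>0$, the number of eigenvalues of $M$ in
$[\lambda^2-\lambda^{-1},\lambda^2+\lambda^{-1}]$ is $O(\lambda^{2/3+\ep})$.
\end{lemma}
\begin{proof}
Let $P$ be the spectral projection on this interval. Put
$\sigma=\lambda^{-1/3}$ and $\rho=\lambda^{\ep/3}\sigma$, with $\ep$ small.
Let $V\subset\Ran P$ be the subspace on which $c_\nu=0$ for
$\abs{\nu}<48\lambda\rho$ at every cone point. Its codimension is
$O(\lambda\rho)$, so it suffices to bound $\dim V$. By \eqref{expansion} and
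\eqref{tail}, a unit vector of $V$ has norm $o(1)$ on the
$12\rho$-neighborhood of $\Sigma$.

Let $M'=\{\dist(\cdot,\Sigma)>10\rho\}$. For $x\in M'$ and $\xi\in\RR^2$,
define a wave packet in the flat disk around $x$ by
$$
\Phi_{x,\xi}(x+z)=g(z)e^{i\xi\cdot z},\qquad
g(z)=\sigma^{-1}e^{-\abs{z}^2/2\sigma^2}\chi_0(\abs{z}/\rho),
$$
with $\chi_0$ as in Step 5 above. For a unit vector $u\in V$, apply
Plancherel's theorem to $g(z)u(x+z)$ and to its image under $\Lap-\lambda^2$.
Integrating in $x$, we obtain
$$
\int_{M'}\!\int\abs{\ang{u,\Phi_{x,\xi}}}^2\,d\xi\,dx\geq c,\qquad
\int_{M'}\!\int(\abs{\xi}^2-\lambda^2)^2\abs{\ang{u,\Phi_{x,\xi}}}^2
\,d\xi\,dx\leq C\lambda^2\sigma^{-2}.
$$
The first inequality therefore persists, with a smaller $c$, if $\xi$ is
restricted to the shell $S=\{\abs{\abs{\xi}-\lambda}\leq C_1/\sigma\}$ with
$C_1$ large. Summing over an orthonormal basis of $V$,
\begin{equation}\label{dimV}
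\dim V\leq C\int_{M'}\int_S\norm{P\Phi_{x,\xi}}^2\,d\xi\,dx.
\end{equation}

Let $\gamma$ be the geodesic from $x$ in the direction
$\theta=\xi/\abs{\xi}$. Let $\tau=\tau(x,\theta)$ be the supremum of the
$t\leq\lambda^{1/3}$ such that $\gamma([0,t])\subset M'$ and
$\dist(\gamma(t'),x)>4\rho$ for $5\rho\leq t'\leq t$. In the plane,
$e^{-it\Lap/2\abs{\xi}}$ carries our Gaussian to one centered at $t\theta$,
of width $(\sigma^2+t^2\abs{\xi}^{-2}\sigma^{-2})^{1/2}$. For
$t\leq\lambda^{1/3}$ this width is $O(\sigma)$. Cut this solution off with
$\chi_0(\abs{z-t\theta}/\rho)$ and transplant it along $\gamma$. For
$0\leq t<\tau$, the result solves the Schr\"odinger equation on $M$ up to
$O(\lambda^{-\infty})$. By Duhamel's formula,
$$
\ang{e^{-it\Lap/2\abs{\xi}}\Phi_{x,\xi},\Phi_{x,\xi}}=O(\lambda^{-\infty})
\qquad(5\rho\leq\abs{t}<\tau),
$$
where negative $t$ follows by conjugation. The function
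$\tau^{-1}\int_{-\tau}^\tau(1-\abs{t}/\tau)e^{its}\,dt$ is nonnegative, and
is bounded below for $\abs{s}\leq1/\tau$. Evaluating it at
$s=(\lambda^2-\Lap)/2\abs{\xi}$ gives
\begin{equation}\label{packet}
\norm{P\Phi_{x,\xi}}^2\leq C\rho/(\rho+\tau).
\end{equation}

We claim that
\begin{equation}\label{distribution}
\abs{\{(x,\theta):\tau(x,\theta)<t\}}\leq C\rho t
\qquad(\rho\leq t\leq\lambda^{1/3}).
\end{equation}
Suppose that $\gamma$ leaves $M'$ before time $t$. Then it lies within
$11\rho$ of $\Sigma$ at one of the $O(t/\rho)$ times $0,\rho,2\rho,\dots$ up
to $t$. The flow preserves area, so this happens on a set of measure
$O(\rho t)$. Suppose instead that $\gamma$ stays in $M'$ until it returns
within $4\rho$ of $x$, at a time $t'\in[5\rho,t]$. Developing the flat tube
around $\gamma$, we find a straight segment in $M_0$ from $x$ to $x$, given
by a vector $z\neq0$ with $\abs{z-t'\theta}\leq4\rho$. On a translation
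surface such a segment is a closed geodesic. Thus $\theta$ is within
$C\rho/\ell$ of the direction of a closed geodesic of some length
$\ell\leq5t$. By (G2) and a dyadic sum in $\ell$, these directions have
measure $O(\rho t)$. This proves \eqref{distribution}.

A dyadic sum in $t$ now bounds the integral of \eqref{packet} over
$(x,\theta)$ by $C\rho^2\log\lambda$. The shell $S$ has area
$O(\lambda/\sigma)$. So \eqref{dimV} gives
$\dim V\leq C\lambda\rho^2\sigma^{-1}\log\lambda=O(\lambda^{2/3+\ep})$.
\end{proof}

\section{Proof of Theorem A}
Part (1) follows from part (2) with $\alpha=1$ and Lemma~\ref{lemma:count}.
To prove part (2), suppose that $\lambda$ is large, $\norm{u}=1$, and
$$
\norm{u}_\omega+\norm{(\Lap-\lambda^2)u}\leq\lambda^{-(2\alpha+12)(m+1)}.
$$
By Lemma~\ref{lemma:count}, $m=O(\lambda^{3/4})$, so $e^{-c\lambda}$ is also
smaller than the right side. Apply Proposition~\ref{prop:planar} with
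$\delta=1/2$ and $R=4(m+1)/\lambda$. Writing $\tf=(\Lap-\lambda^2)\tu$, we
obtain
\begin{equation}\label{eta}
\eta:=\norm{u-\tu}+\norm{\tu}_\omega+\norm{\tf}
\leq\lambda^{-(\alpha+3)(m+1)}.
\end{equation}

Fix a unit vector $e$ whose direction contains no saddle connection. The
straight-line flow in this direction is defined almost everywhere and
preserves area. Hence
$$
Tv(x)=v(x+e/\lambda)
$$
defines a unitary operator on $L^2(M)$. It does not preserve $H^1(M)$, since
the flow cuts the surface at the cone points. Nevertheless,
\begin{equation}\label{translates}
T^j\tu\in\dom,\qquad(\Lap-\lambda^2)T^j\tu=T^j\tf\qquad(0\leq j\leq m).
\end{equation}
Indeed, $j/\lambda<R/4$. On $\{\dist(\cdot,\Sigma)>R/2\}$ the flow for time
$j/\lambda$ is a local isometry, so the equation holds there. On $B(p,3R/4)$,
the function $T^j\tu$ is the pullback of a translate of the Euclidean
solution that defines $\tu$, and $T^j\tf=0$. These open sets cover $M$. Next,
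fix a disk $\omega'$ with closure in $\omega\cap M_0$. Since $m/\lambda\to0$,
we also have $\norm{T^j\tu}_{\omega'}\leq\norm{\tu}_\omega$ for
$0\leq j\leq m$.

Let $P$ be the spectral projection on
$[\lambda^2-\lambda^{-\alpha},\lambda^2+\lambda^{-\alpha}]$. It has rank $m$,
so the vectors $PT^j\tu$, $0\leq j\leq m$, are linearly dependent. Thus
$Pq(T)\tu=0$ for a nonzero polynomial $q$ of degree $d\leq m$. Multiplying by
a constant, we may write $q=q_1\cdots q_d$, where each factor is either
$z-\zeta$ or $1-\zeta z$, with $\abs{\zeta}\leq1$. Put $v_0=\tu$ and
$v_i=q_i(T)v_{i-1}$. Each $v_i$ is a combination of the $T^j\tu$ whose
coefficients have absolute sum at most $2^m$. By \eqref{translates}, and
since $Pv_d=0$,
\begin{equation}\label{vi}
\norm{v_i}_{\omega'}\leq2^m\eta\quad(0\leq i\leq d),\qquad
\norm{v_d}\leq\lambda^\alpha\norm{(\Lap-\lambda^2)v_d}
\leq\lambda^\alpha2^m\eta.
\end{equation}

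We now remove the factors one at a time. For any $v\in L^2(M)$ we claim that
\begin{equation}\label{onefactor}
\norm{v}\leq C\lambda\big(\norm{v}_{\omega'}+\norm{q_i(T)v}\big).
\end{equation}
Let $g=q_i(T)v$. If $q_i=1-\zeta z$, then $\abs{v}\leq T\abs{v}+\abs{g}$
pointwise. Apply (G1) to a smaller disk concentric with $\omega'$. It shows
that for almost every $x$ there is $0\leq j\leq C\lambda$ with
$x+je/\lambda\in\omega'$. Iterating the pointwise inequality up to that $j$
gives
$$
\abs{v}\leq\sum_{0\leq j\leq C\lambda}T^j\big(1_{\omega'}\abs{v}+\abs{g}\big),
$$
and \eqref{onefactor} follows. If $q_i=z-\zeta$, then
$\abs{v}\leq T^{-1}(\abs{v}+\abs{g})$, and we argue in the same way with the
backward flow.

Applying \eqref{onefactor} to $v_{d-1},\dots,v_0$ in turn, and using
\eqref{vi} and \eqref{eta}, we get
$$
\norm{\tu}\leq(2C\lambda)^m\lambda^\alpha2^m\eta
\leq\lambda^{2m+\alpha}\eta\leq\lambda^{-3}.
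$$
This contradicts $\norm{\tu}\geq1-\eta$.\qed

\section{Nondegeneracy}
For Theorem~B we do not need to bound the size of a cluster. It is enough to
know that all the states in it move at the same speed when $M$ is stretched.
States with different speeds can stay together only for a very short range of
parameters.

The Laplacian of $M_a$ is unitarily equivalent to the operator of the form
$$
Q_\mu(v)=\mu\norm{\pa_xv}^2+\norm{\pa_yv}^2,\qquad\mu=a^{-2},
$$
on the fixed surface $M$. Fix $\alpha>6$. Let $V(\mu,\lambda)$ be the
spectral subspace of this operator for
$[\lambda^2-\lambda^{-\alpha},\lambda^2+\lambda^{-\alpha}]$. Let
$o_\mu(\lambda)$ be the difference between the largest and smallest values of
$\norm{\pa_xv}^2$ on unit vectors $v\in V(\mu,\lambda)$, or $0$ if there are
none.

\begin{lemma}\label{lemma:nondeg}
For all $\mu>0$ outside a set of Hausdorff dimension at most $6/\alpha$, we
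have $o_\mu(\lambda)\to0$ as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
Fix $\gamma>0$ and compact intervals $I$, $I'$ in $(0,\infty)$, with $I$ in
the interior of $I'$. For large $\ell$, let $B_\ell$ be the set of $\mu\in I$
such that $o_\mu(\lambda)\geq\gamma$ for some $\lambda\in[\ell,2\ell]$. We
show that $B_\ell$ is covered by $O(\ell^6)$ intervals of length
$O(\ell^{-\alpha})$. The set of $\mu$ lying in infinitely many $B_{2^j}$ then
has dimension at most $6/\alpha$. A countable union over $I$ and $\gamma$
finishes the proof.

Let $S_n(\mu)$ be the sum of the $n$ lowest eigenvalues. It is the minimum of
$\sum_iQ_\mu(v_i)$ over orthonormal $n$-tuples in $H^1(M)$. Hence it is
nonnegative, nondecreasing and concave on $(0,\infty)$. On $I'$ we therefore
have $0\leq S_n'\leq S_n/\mu\leq Cn^2$. So the positive measure $-S_n''$ has
mass $O(n^2)$ on $I'$.

Put $w=\ell^{-\alpha}$ and $t=8w/\gamma$. Let $\mu\in B_\ell$, with
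corresponding $\lambda$. Let $u_1,\dots,u_{n-1}$ be orthonormal
eigenfunctions for all the eigenvalues below the interval defining
$V(\mu,\lambda)$. Then $n\leq C\ell^2$, and the $n$-th eigenvalue lies in
that interval. Choose unit vectors $v_\pm\in V(\mu,\lambda)$ with
$\norm{\pa_xv_-}^2-\norm{\pa_xv_+}^2\geq\gamma$. Testing with
$(u_1,\dots,u_{n-1},v_\pm)$ gives
$$
S_n(\mu\pm t)\leq S_n(\mu)+2w
\pm t\Big(\sum_{i<n}\norm{\pa_xu_i}^2+\norm{\pa_xv_\pm}^2\Big).
$$
Adding the two inequalities,
$$
S_n(\mu+t)+S_n(\mu-t)-2S_n(\mu)\leq4w-t\gamma=-t\gamma/2.
$$
Thus $-S_n''$ has mass at least $\gamma/2$ on $(\mu-t,\mu+t)$. The measure
$-\sum_{n\leq C\ell^2}S_n''$ has total mass $O(\ell^6)$ on $I'$. Hence a
$2t$-separated subset of $B_\ell$ has $O(\ell^6)$ points, and a maximal one
gives the required cover.
\end{proof}

\section{Proof of Theorem B}
Let $6<\alpha<N-3$, and let $\mu=a^{-2}$ lie outside the exceptional set of
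Lemma~\ref{lemma:nondeg}. We show that every nonempty open
$\omega\subset M_a$ controls with loss $C\lambda^N$. Letting $\alpha$
increase to $N-3$ then gives the stated bound on the dimension. The statement
for polygons follows by unfolding.

We work on $M_a$ from now on. Let $P$ be the spectral projection on
$[\lambda^2-\lambda^{-\alpha},\lambda^2+\lambda^{-\alpha}]$, and let $D$
denote either $\pa_x$ or $\pa_y$. On unit vectors $v\in\Ran P$ we have
$\norm{\pa_xv}^2+\norm{\pa_yv}^2=\lambda^2+o(1)$. So Lemma~\ref{lemma:nondeg}
gives, for both choices of $D$,
\begin{equation}\label{scalar}
\norm{Dv}^2-\norm{Dv'}^2=o(1)\quad
\text{uniformly over unit vectors }v,v'\in\Ran P.
\end{equation}

Suppose that the estimate fails. Then there are $\lambda\to\infty$ and unit
vectors $u$ with
$\norm{u}_\omega+\norm{(\Lap-\lambda^2)u}\leq\lambda^{-N}$. Apply
Proposition~\ref{prop:planar} with $R=1/\lambda$ and
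$N(1-\delta)>\alpha+3$. We obtain $\tu$, planar near $\Sigma$, with
$$
\norm{u-\tu}=o(1),\qquad
\tf:=(\Lap-\lambda^2)\tu=o(\lambda^{-\alpha-1})\quad\text{in }L^2.
$$
Because $\tu$ is planar near $\Sigma$ and lies in $H^2_{\mathrm{loc}}(M_0)$,
we have $D\tu\in H^1(M_a)$. The identity
\begin{equation}\label{derivative}
\ang{\nabla D\tu,\nabla g}-\lambda^2\ang{D\tu,g}=-\ang{\tf,Dg}
\end{equation}
holds for $g\in C_c^\infty(M_0)$, and hence for all $g\in H^1(M_a)$. By the
spectral theorem, $(\Lap-\lambda^2)^{-1}(1-P)$ has norm
$O(\lambda^{\alpha+1})$ from $L^2$ to $H^1$. Applying this operator to $\tf$
shows that $\norm{(1-P)\tu}_{H^1}=o(1)$. Taking
$g=(\Lap-\lambda^2)^{-1}(1-P)D\tu$ in \eqref{derivative} shows that
$\norm{(1-P)D\tu}=o(1)$. The unit vector $U=P\tu/\norm{P\tu}$ therefore
satisfies
$$
\norm{U}_\omega=o(1),\qquad\norm{(1-P)DU}=o(1).
$$

Put $V=PDU$ and $s=\norm{DU}^2$. Then $\norm{V}^2\leq s$ and
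$s-\norm{V}^2=o(1)$. Skew-symmetry gives $\ang{DV,U}=-\norm{V}^2$, and
\eqref{scalar} gives $\norm{DV}^2=(s+o(1))\norm{V}^2$. Hence
$$
\norm{DV+sU}^2=s\big(s-\norm{V}^2\big)+o(1)\norm{V}^2=o(1)\,s.
$$
Thus $U$ nearly solves an ordinary differential equation in each coordinate
direction:
\begin{equation}\label{system}
DU=V+g_1,\qquad DV=-sU+g_2,\qquad
\norm{g_1}+(1+\sqrt{s})^{-1}\norm{g_2}=o(1).
\end{equation}

Let $I'\subset I$ be bounded open intervals. Solutions of $y''+sy=0$ satisfy
$\norm{y}_{L^2(I)}\leq C\norm{y}_{L^2(I')}$, with $C$ independent of
$s\geq0$. The Duhamel kernels for $g_1$ and $g_2$ in \eqref{system} are
$\cos(t\sqrt{s})$ and $\sin(t\sqrt{s})/\sqrt{s}$. So on each line the
equations in \eqref{system} imply
\begin{equation}\label{ode}
\norm{U}_{L^2(I)}\leq C\big(\norm{U}_{L^2(I')}+\norm{g_1}_{L^2(I)}
+(1+\sqrt{s})^{-1}\norm{g_2}_{L^2(I)}\big).
\end{equation}

Consider open rectangles embedded in $M_0$ with sides parallel to the axes.
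Call such a rectangle \emph{dark} if the norm of $U$ on it tends to zero.
Suppose that a rectangle $I\times J$ meets a dark one. Then it contains a
dark rectangle $I'\times J'$. Squaring \eqref{ode} with $D=\pa_x$ and
integrating over $J'$ shows that $I\times J'$ is dark. Doing the same with
$D=\pa_y$ shows that $I\times J$ is dark. There is a dark rectangle in
$\omega$, and $M_0$ is connected. Hence every rectangle is dark.

Finally, finitely many rectangles cover $M_a$ up to a null set. Indeed, we
may take $4k$ small squares with a corner at each cone point of angle
$2\pi k$, and use compactness elsewhere. It follows that $\norm{U}\to0$,
which contradicts $\norm{U}=1$.\qed

\begin{thebibliography}{99}
\bibitem{Ha} A.~Hassell, \emph{Ergodic billiards that are not quantum unique
ergodic}, with an appendix by the author and L.~Hillairet, Ann. of Math.
\textbf{171} (2010), 605--618.
\end{thebibliography}

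\end{document}
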